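# Automorphic points in the Galois deformation spaces of $\mathrm{GL}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article shows that the density theorem of Gouvêa and Mazur fails for $\mathrm{GL}_n$ over $\mathbb Q$, for every $n\geq3$. Let $F$ be a totally real or CM field, $p$ an odd prime unramified in $F$, and $\bar r$ an absolutely irreducible, decomposed generic mod $p$ Galois representation of $F$ of dimension $n$. We bound the dimension of any closed subscheme of the deformation space of $\bar r$ in whose rigid generic fibre the automorphic points are Zariski dense. The bound is the expected dimension of the essentially self-dual locus. In particular, for $n\geq3$ the automorphic points are Zariski dense in no irreducible component of the rigid deformation space.

**Contents.** 1. Introduction. 2. Review of deformation spaces and notations. 3. Nilpotent pencils with Frobenius structure. 4. Iwasawa modules and infinitesimal relations. 5. Global theory: dimension of automorphic families.

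## 1 Introduction

The $p$-adic Galois representations lifting a fixed $\bar r:G_{F,S}\to\mathrm{GL}_n(\overline{\mathbb F}_p)$ form a rigid analytic space $\mathfrak X(\bar r)$. It contains the countable set of automorphic points, attached to regular algebraic cuspidal representations of $\mathrm{GL}_n(\mathbb A_F)$. A basic problem is to decide whether this set is Zariski dense; see the introductions of [Ch1] and [HMS]. In this paper I give a negative answer for $n\geq3$, component by component, when $F$ is totally real or CM and $p$ is odd and unramified in $F$.

For $F=\mathbb Q$ and $n=2$, density was proved by Gouvêa and Mazur [GM] and by Böckle [Bö], under mild hypotheses on an odd $\bar r$. Their infinite fern was extended to conjugate self-dual deformation spaces in [Ch1], [HMS] and [HS]. Without self-duality one expects the opposite behaviour. Calegari and Mazur [CM] found nearly ordinary families over imaginary quadratic fields in which the automorphic points are not dense. Ash, Pollack and Stevens [APS] found $p$-adically rigid classes for $\mathrm{GL}_3/\mathbb Q$, and conjectured that families with dense classical points are essentially self-dual. Childers [Chi] constructed families with few automorphic points for general groups over certain CM fields. These results concern particular families. As far as I know, the question was open for an arbitrary component of $\mathfrak X(\bar r)$, already for $\mathrm{GL}_3/\mathbb Q$.

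Let $F^+$ be the maximal totally real subfield of $F$, and put

$$
b(F,n)=\begin{cases}1+[F:\mathbb Q]\,\lfloor n/2\rfloor(\lfloor n/2\rfloor+1)&\text{if $F$ is totally real,}\\[2pt] 1+[F^+:\mathbb Q]\,n(n+1)/2&\text{if $F$ is CM.}\end{cases}
$$

This is the expected dimension of the locus of essentially self-dual, respectively essentially conjugate self-dual, representations. Assume that $\bar r$ is absolutely irreducible and decomposed generic. This assumption is used only to know the Hodge–Tate weights of the automorphic points (§2.3).

The main result (Thm. 5.6) is the following. *Let $A$ be a quotient of the deformation ring of $\bar r$ which is a domain of characteristic $0$. If the automorphic points are Zariski dense in its rigid generic fibre $A^{\mathrm{rig}}$, then*

$$\dim A^{\mathrm{rig}}\leq b(F,n).$$

No condition is imposed on the automorphic representations at $p$. It follows that *for $n\geq3$ the automorphic points are Zariski dense in no irreducible component of $\mathfrak X(\bar r)$* (Cor. 5.7). For $\mathrm{GL}_3/\mathbb Q$, for example, the components have expected dimension $5$, the bound is $3$, and it is attained by symmetric squares.

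The Hodge–Tate weights of an automorphic point are symmetric, so density forces relations among the coefficients of the Sen polynomials on $A^{\mathrm{rig}}$. Counting these relations is not enough. The point of the proof is that, on the generic fibre of a formal scheme, a coefficient of degree $j$ accounts for $j$ dimensions rather than one.

In §3, I define a Frobenius-twisted Hitchin map in characteristic $p$ and bound the dimension of its fibres (Prop. 3.4). The argument adapts the proof that the global nilpotent cone is isotropic, due to Laumon, Faltings and Ginzburg (see [Gi]).

In §4, I show that relations in the enveloping algebra give equations for the characteristic variety of an Iwasawa module (Prop. 4.2). The idea of taking symbols of central elements at radii close to $1$ is due to Sorgdrager [So], who treats $\mathrm{GL}_2$ and a fixed infinitesimal character. I need it in families and in all ranks. I combine it with the miracle flatness argument of Gee and Newton [GN].

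In §5, I apply this to the completed homology of definite unitary groups (Thm. 5.5). I then pass to $\mathrm{GL}_n$ through the congruences of Harris–Lan–Taylor–Thorne [HLTT] and Scholze [Sch].

Finally, I point out what is not proved here. Density refers to the Zariski topology of the rigid space, as in [GM] and [Ch1]; the weaker notion of density in $\operatorname{Spec}A$ is not decided. Nor do I prove that a family of dimension at most $b(F,n)$ with dense automorphic points is essentially self-dual.

## 2 Review of deformation spaces and notations

### 2.1 Families

Let $p$ be an odd prime and fix $\overline{\mathbb Q}_p\simeq\mathbb C$. Let $E/\mathbb Q_p$ be a sufficiently large finite extension, containing $\mu_p$ and the images of all embeddings of the fields under consideration. Denote by $\mathcal O$, $\varpi$, $k$ its ring of integers, a uniformizer and its residue field, and put $\kappa=\bar k$. We normalize $\operatorname{val}(p)=1$. The cyclotomic character is $\varepsilon$.

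Let $F$ be a number field and $S$ a finite set of rational primes containing $p$. For a continuous semisimple $\bar r:G_{F,S}\to\mathrm{GL}_n(k)$, let $R_{\bar r}$ be the universal deformation ring of the associated determinant [Ch2]. It is a complete Noetherian local $\mathcal O$-algebra, topologically generated by the coefficients of characteristic polynomials. It is Mazur's deformation ring if $\bar r$ is absolutely irreducible.

For a complete Noetherian local $\mathcal O$-algebra $A$ with residue field $k$, denote by $A^{\mathrm{rig}}$ the generic fibre of $\operatorname{Spf}A$. A *point* of $A$ is a $\overline{\mathbb Q}_p$-point of $A^{\mathrm{rig}}$. A point $x$ of $R_{\bar r}$ corresponds to a semisimple representation $r_x$.

We call a quotient $A$ of $R_{\bar r}$ a *family* if it is a domain of characteristic $0$. Then $A^{\mathrm{rig}}$ is reduced and irreducible of dimension $\dim A-1$. The irreducible components of $\mathfrak X(\bar r):=R_{\bar r}^{\mathrm{rig}}$ come from the minimal primes not containing $p$ [Co].

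**Lemma 2.1.** *Let $B\to A$ be a local morphism of complete Noetherian local $\mathcal O$-algebras with residue field $k$. If $A$ is topologically generated by elements integral over $B$, then $A$ is finite over $B$.*

*Proof.* Let $\mathfrak a\supset\mathfrak m_BA$ be a prime. The domain $A/\mathfrak a$ is topologically generated by elements algebraic over $k$. Each of them generates a subfield, which embeds in the residue field $k$. So $A/\mathfrak a=k$. Hence $A/\mathfrak m_BA$ is Artinian, and the topological Nakayama lemma applies. ∎

### 2.2 Sen polynomials

For each embedding $\sigma:F\to E$ there is a monic polynomial $P_\sigma(T)$ of degree $n$, whose coefficients are analytic functions on $\mathfrak X(\bar r)$ and whose roots at $x$ are the $\sigma$-Hodge–Tate–Sen weights of $r_x$. This is Sen's theory in families; see [DPS] for representations and [PQ] for pseudorepresentations. We give $\varepsilon$ the weight $-1$.

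If $P$ is a monic polynomial of degree $N$, we write $P^{[j]}$ for the coefficient of $T^{N-j}$, and give it *weight* $j$.

### 2.3 Automorphic points

Assume that $F$ is totally real or CM, with complex conjugation $c$ (trivial in the first case). Let $\pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_n(\mathbb A_F)$ of weight $\lambda=(\lambda_{\sigma,j})$, unramified outside $S$. Let $r_\pi$ be its Galois representation ([HLTT], [Sch]). We say that $x$ is *automorphic of weight $\lambda$* if $r_x\simeq r_\pi$ for such a $\pi$ and, at $x$,

$$P_\sigma(T)=\prod_{j=1}^n(T-\lambda_{\sigma,j}-n+j)\quad\text{for all }\sigma.\tag{2.1}$$

The equality (2.1) is automatic if $\bar r$ is absolutely irreducible and decomposed generic ([A'C], [He]; the totally real case reduces to the CM case by quadratic base change). Here *decomposed generic* means that there is a prime $\ell\notin S$, totally split in $F$, such that for each $v\mid\ell$ the eigenvalues of $\bar r(\mathrm{Frob}_v)$ satisfy $\alpha_i/\alpha_j\neq\ell$ for $i\neq j$. We make no further use of these two conditions.

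By Clozel's purity lemma [Cl, Lem. 4.9], at each automorphic point there is an integer $w$ such that

$$P_{\sigma c}(T)=(-1)^nP_\sigma(w-T)\quad\text{for all }\sigma.\tag{2.2}$$

By [Cl, Thm. 3.13], the automorphic points of a given weight are permuted by $\operatorname{Gal}(\overline{\mathbb Q}_p/E)$. So in questions of density we may enlarge $E$ and replace a family by any component of its base change.

## 3 Nilpotent pencils with Frobenius structure

### 3.1 Preliminaries and notations

Varieties in this section are over $\kappa$. For a matrix $\xi$, denote by $\xi^{(p)}$ the matrix of $p$-th powers of its entries. Let $I$ be a finite set with a permutation $\tau\mapsto\tau^-$, and let $N_\tau$ be positive integers with $N_{\tau^-}=N_\tau$. Put

$$\mathbb V=\prod_{\tau\in I}\mathrm M_{N_\tau},\qquad \nu=\sum_\tau\frac{N_\tau(N_\tau-1)}2,\qquad\beta=\sum_\tau\frac{N_\tau(N_\tau+1)}2 .$$

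For $\xi=(\xi_\tau)\in\mathbb V$ and a variable $s$, define $\Phi(s)=(\Phi_\tau(s))$ by

$$\Phi_\tau(s)=\xi_\tau+s\,\xi_{\tau^-}^{(p)}.$$

Let $\mathcal B$ be the variety of tuples $(Q_\tau)_{\tau\in I}$ of monic polynomials in $T$ of degree $N_\tau$, with coefficients in $\kappa[s]$, such that

$$\deg_sQ_\tau^{[j]}\leq j,\quad\text{and the coefficient of $s^j$ in $Q_\tau^{[j]}$ is }Q_{\tau^-}^{[j]}(0)^p.\tag{3.1}$$

We call

$$h:\mathbb V\to\mathcal B,\qquad \xi\mapsto\big(\det(T-\Phi_\tau(s))\big)_\tau$$

the *Hitchin map*.

### 3.2 The Liouville form

Let $L$ be a finitely generated field over $\kappa$ and $x\in\mathrm M_N(L)$ a nilpotent matrix. Choose $g\in\mathrm{GL}_N(L)$ with $g^{-1}xg$ strictly upper triangular, and put

$$\theta_g(x)=\operatorname{tr}(x\,\mathrm dg\,g^{-1})\in\Omega_{L/\kappa}.$$

Multiplying $g$ on the right by an upper triangular $b$ adds $\operatorname{tr}(g^{-1}xg\cdot\mathrm db\,b^{-1})=0$. So $\theta_g(x)$ depends only on the flag defined by $g$.

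**Lemma 3.1.** *The form $\theta(x):=\theta_g(x)$ does not depend on $g$.*

*Proof.* Fix $a$ with $x=aJa^{-1}$ and $J\in\mathrm M_N(\kappa)$, and write $g=ag'$. Then
$$\theta_g(x)=\operatorname{tr}(x\,\mathrm da\,a^{-1})+\theta_{g'}(J).$$
It suffices to show that $\theta_{g'}(J)=0$ whenever $J$ is constant. We use induction on $N$.

The first column $v$ of $g'$ lies in $\ker J$. Let $i$ be maximal with $v\in\operatorname{im}J^i$. Then $v$ is the end of a Jordan chain of length $i+1$ which spans a direct summand of the $L[J]$-module $L^N$. There is a constant vector $v_0\in\ker J$ with the same $i$. Hence $v=zv_0$ for some $z\in\mathrm{GL}_N(L)$ commuting with $J$. Choose a constant invertible $g_0$ with first column $v_0$. Then

$$g'=zg_0\begin{pmatrix}1&*\\0&g_1\end{pmatrix},\qquad g_0^{-1}Jg_0=\begin{pmatrix}0&*\\0&J_1\end{pmatrix},$$

and $\theta_{g'}(J)=\operatorname{tr}(J\,\mathrm dz\,z^{-1})+\theta_{g_1}(J_1)$. The first term vanishes, because for every derivation $\partial$ the matrix $\partial z\cdot z^{-1}$ commutes with the nilpotent matrix $J$. The second vanishes by induction. ∎

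**Lemma 3.2.** *If $x+sy\in\mathrm M_N(L[s])$ is nilpotent, then $\theta(x+y)=\theta(x)+\theta(y)$.*

*Proof.* Choose a complete flag of $L(s)^N$ stable under $x+sy$. It extends to a morphism from $\mathbb P^1_L$ to the flag variety, which lifts Zariski locally to a morphism $g$ to $\mathrm{GL}_N$. Let $\mathrm d$ act on coefficients, with $\mathrm ds=0$.

The expression $\operatorname{tr}((x+sy)\,\mathrm dg\,g^{-1})$ is independent of the lift. It is regular on $\mathbb A^1_L$ and has at most a simple pole at $\infty$. So it equals $\omega_0+s\omega_1$ with $\omega_i\in\Omega_{L/\kappa}$. Evaluating at $s=0,\infty,1$ gives $\omega_0=\theta(x)$, $\omega_1=\theta(y)$ and $\omega_0+\omega_1=\theta(x+y)$. ∎

### 3.3 Fibres of the Hitchin map

For nilpotent orbits $O,O'\subset\mathrm M_N$, let $W(O,O')$ be the variety of $(x,y)\in O\times O'$ such that $x+sy$ is nilpotent.

**Lemma 3.3.** $\dim W(O,O')\leq\frac12(\dim O+\dim O'+N^2-N)$.

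*Proof.* Let $L$ be the function field of an irreducible component and $(x,y)$ its generic point. The $L$-vector space $[\mathfrak{gl}_N,x]$ has dimension $\dim O$. It carries the nondegenerate alternating form
$$\omega_x([a_1,x],[a_2,x])=\operatorname{tr}(x[a_1,a_2]).$$

Write $x=aJa^{-1}$ with $J$ a Jordan matrix. Then $\theta(x)=\operatorname{tr}(Ja^{-1}\mathrm da)$, and $\partial x=[\partial a\cdot a^{-1},x]$ for $\partial\in\operatorname{Der}_\kappa(L)$. Hence
$$\mathrm d\theta(x)(\partial_1,\partial_2)=-\omega_x(\partial_1x,\partial_2x).$$

The same holds for $y$ and $x+y$. By Lem. 3.2, the injective map $\partial\mapsto(\partial x,\partial y,\partial(x+y))$ has isotropic image for $\omega_x\oplus\omega_y\oplus(-\omega_{x+y})$. This symplectic space has dimension at most $\dim O+\dim O'+N^2-N$, and $\dim_L\operatorname{Der}_\kappa(L)$ is the dimension of the component. ∎

**Proposition 3.4.** *Every fibre of $h$ has dimension at most $\nu$.*

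*Proof.* The coordinates of $h$ are homogeneous polynomials of positive degree. So the asymptotic cone of any fibre is contained in $h^{-1}(0)$, and it suffices to treat this fibre.

Let $L$ be the function field of an irreducible component of $h^{-1}(0)$, with generic point $(\xi_\tau)$. Write $\xi_\tau=a_\tau J_\tau a_\tau^{-1}$, where $J_\tau$ is a nilpotent Jordan matrix with orbit $O_\tau$. Put

$$x_\tau=(a_{\tau^-}^{(p)})^{-1}\,\xi_\tau\,a_{\tau^-}^{(p)}.$$

Then $x_\tau+sJ_{\tau^-}$ is nilpotent. So $x_\tau$ is an $L$-point of the fibre over $J_{\tau^-}$ of the $\mathrm{GL}_{N_\tau}$-equivariant map $W(O_\tau,O_{\tau^-})\to O_{\tau^-}$. By Lem. 3.3, this fibre has dimension at most

$$\nu_\tau:=\tfrac12(\dim O_\tau-\dim O_{\tau^-}+N_\tau^2-N_\tau).$$

Since $\kappa$ is perfect, the entries of $\mathrm dx_\tau$ span a subspace of $\Omega_{L/\kappa}$ of dimension at most $\nu_\tau$. The entries of $\mathrm d\xi_\tau$ span the same subspace, because $\mathrm d(a_{\tau^-}^{(p)})=0$. These subspaces generate $\Omega_{L/\kappa}$. Hence the component has dimension at most $\sum_\tau\nu_\tau=\nu$. ∎

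## 4 Iwasawa modules and infinitesimal relations

### 4.1 Preliminaries and notations

Let $\mathfrak L$ be a finite product of matrix rings $\mathrm M_N(\mathcal O_L)$, with each $L/\mathbb Q_p$ finite and unramified. Then
$$\mathfrak L\otimes_{\mathbb Z_p}\mathcal O=\prod_{\tau\in I}\mathrm M_{N_\tau}(\mathcal O),$$
where $I$ is the disjoint union, over the factors, of the sets $\operatorname{Hom}(L,E)$. Let $\tau^-$ be the composite of $\tau$ with the inverse of the arithmetic Frobenius. We use the notations of §3.1.

Put $\mathfrak g=\mathfrak L\otimes E$. Let $\mathsf E_\tau$ be the matrix whose entries are the standard basis vectors of the factor $\tau$ of $\mathfrak g$. We identify $\operatorname{Sym}(\mathfrak L\otimes\kappa)$ with the coordinate ring of $\mathbb V$ by sending $\mathsf E_\tau$ to $\xi_\tau$.

The group $K=1+p^2\mathfrak L$ is uniform of dimension $D=\nu+\beta$. Put $\Lambda=\mathcal O[[K]]$. Choose a $\mathbb Z_p$-basis $x_1,\dots,x_D$ of $\mathfrak L$, and put $b_i=[\exp(p^2x_i)]-1$.

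Let $\Lambda'=\Lambda[[t_1,\dots,t_\delta]]$, with $\delta\geq0$ central variables. For rational numbers $0<\rho,\eta<1$, define

$$v_{\rho,\eta}\Big(\sum c_{\gamma,\alpha}t^\gamma b^\alpha\Big)=\min\big(\operatorname{val}(c_{\gamma,\alpha})+\eta|\gamma|+\rho|\alpha|\big).$$

By [ST, §4], this is a valuation. The graded ring of $\Lambda'$ is the commutative polynomial ring $k[\varpi,t,X]$, where $X_i$ is the symbol of $b_i$. We identify $X_i$ with $x_i\bmod p$, so that $k[X]=\operatorname{Sym}(\mathfrak L\otimes k)$.

Let $\mathcal D_{\rho,\eta}$ be the completion of $\Lambda'[1/p]$. Its graded ring is $k[\varpi^{\pm1},t,X]$. It contains the ring $\mathcal H$ of analytic functions on the open unit polydisc in the variables $t$. It also receives $U(\mathfrak g)$, through $p^2x_i=\log(1+b_i)$. For $\delta=0$ we write $\mathcal D_\rho$; the limit of these rings is the distribution algebra $D(K,E)$.

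For a finitely generated $\Lambda$-module $N$, let $\dim N$ be the Krull dimension of its $\mathfrak m_\Lambda$-adic graded module over $k[\varpi,X]$. The *characteristic variety* $\operatorname{Ch}(N)\subset\mathbb V$ is the support of $\operatorname{gr}(N/\varpi N)$.

We recall some facts from [Ve, §3] and [GN, App. A]. Multiplicities are additive in exact sequences. For $N\neq0$, the first nonzero $\operatorname{Ext}^j_\Lambda(N,\Lambda)$ has $j=D+1-\dim N$. If it is the only nonzero one, $N$ is called *Cohen–Macaulay*. In that case every nonzero submodule of $N$ has dimension $\dim N$.

If $f\in\operatorname{End}_\Lambda(N)$ satisfies $f^aN\subset\mathfrak m_\Lambda N$ for some $a$, then

$$\dim N/fN\geq\dim N-1.\tag{4.1}$$

Indeed, $N/\mathfrak m_\Lambda^iN$ is filtered by $ai$ quotients of $N/(fN+\mathfrak m_\Lambda^iN)$, and one compares Hilbert functions.

### 4.2 Symbols

Let $M=(\Lambda')^u/J$ be a $\varpi$-torsion free module, and let $\mathbf e_1,\dots,\mathbf e_u$ be the basis of $(\Lambda')^u$. Denote by $\bar J_{\rho,\eta}$ the closure of $J[1/p]$ in $\mathcal D_{\rho,\eta}^u$.

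For $0\neq f\in(\Lambda')^u$, define $\operatorname{in}(f)\in k[t,X]^u$ as follows. Divide $f$ by the largest possible power of $\varpi$ and reduce modulo $\varpi$. Keep the terms $t^\gamma b^\alpha\mathbf e_l$ for which $(|\gamma|,|\alpha|)$ is lexicographically minimal, and replace $b$ by $X$. Let $J_0\subset k[t,X]^u$ be the bihomogeneous submodule generated by the $\operatorname{in}(f)$ for $0\neq f\in J$.

**Lemma 4.1.** *There is $\eta$ such that, for all sufficiently small $\rho$, the symbol of every nonzero element of $\bar J_{\rho,\eta}$ lies in $J_0[\varpi^{\pm1}]$.*

*Proof.* Since $M$ is $\varpi$-torsion free, we can choose finitely many $f_i\in J$, not divisible by $\varpi$, whose initial forms generate $J_0$. If $\eta$ is small, and $\rho$ is small relative to $\eta$, then the symbol of each $f_i$ for $v=v_{\rho,\eta}$ is $\operatorname{in}(f_i)$.

Choose a set $\mathcal M$ of monomials $t^\gamma X^\alpha\mathbf e_l$ forming a basis of $k[t,X]^u/J_0$. The ring $\Lambda'$ is complete for $v$, and $v$ takes only finitely many values below any bound. By successive approximation, every $f\in(\Lambda')^u$ can be written as

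$$f=\sum_i a_if_i+f',\qquad v(a_if_i)\geq v(f),$$

where $f'$ involves only monomials from $\mathcal M$.

If $f\in J$, then $f'\in J$. This forces $f'=0$, since otherwise $\operatorname{in}(f')$ would be a nonzero element of $J_0$ in the span of $\mathcal M$. So the symbol of $f$ lies in $J_0[\varpi]$. Finally, a nonzero element of $\bar J_{\rho,\eta}$ has the same symbol as some element of $J[1/p]$. ∎

**Proposition 4.2.** *Let $z\in U(\mathfrak g)$ have degree at most $e$, where $e\geq1$. Assume that its image $q$ in $\operatorname{Sym}^e\mathfrak g$ lies in $\operatorname{Sym}^e(\mathfrak L\otimes\mathcal O)$, and let $\bar q$ be the resulting polynomial function on $\mathbb V$. Let $\zeta\in\mathcal H$, and assume that*

$$(z-\zeta)\mathbf e_l\in\bar J_{\rho,\eta}\quad\text{for all }l,\rho,\eta.$$

*Then $\bar q(\Phi(s))=0$ in $\kappa[s]$ at every point of $\operatorname{Ch}(M/(t_1,\dots,t_\delta)M)$.*

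*Proof.* Write $\bar q(\Phi(s))=\sum_jq_js^j$ with $q_j\in k[X]$. Fix $\eta$ as in Lem. 4.1. Take
$$\rho=\frac1{p^m(p-1)},$$
where $m$ is a large multiple of $[k:\mathbb F_p]$. Let $\bar p$ be the symbol of $p$.

The series $\log(1+b_i)$ has exactly two terms of minimal valuation, those of degrees $p^m$ and $p^{m+1}$. So $p^{m+2}x_i$ has valuation $1/(p-1)$ and symbol

$$X_i^{p^m}+\bar p^{-1}X_i^{p^{m+1}}.$$

Write an entry of $\xi_\tau$ as $\sum_ic_iX_i$ with $c_i\in k$. The same entry of $\xi_{\tau^-}$ is $\sum_ic_i^{1/p}X_i$, and $c_i^{p^m}=c_i$. Hence the entries of $p^{m+2}\mathsf E_\tau$ have as symbols the entries of

$$\xi_\tau^{(p^m)}+\bar p^{-1}\xi_{\tau^-}^{(p^{m+1})}.$$

Now consider $p^{(m+2)e}(z-\zeta)$. The contribution of the terms of $z$ of degree less than $e$ has valuation tending to infinity with $m$. The same is true of the contribution of $\zeta$, because $v_{\rho,\eta}(\zeta)$ does not depend on $\rho$. So for large $m$ this element has valuation at least $e/(p-1)$, and its class in that degree is

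$$\sum_jq_j^{p^m}\bar p^{-j}.$$

The element $\bar p$ is a nonzero constant times a positive power of $\varpi$. Lem. 4.1 therefore gives $q_j^{p^m}\mathbf e_l\in J_0$ for all $j$ and $l$.

Setting $t=0$ maps $J_0$ into the graded module of relations of $M/(\varpi,t)M$. So $q_j^{p^m}$ annihilates $\operatorname{gr}(M/(\varpi,t)M)$, and $q_j$ vanishes on its support. ∎

### 4.3 Flatness

The first half of the next proof is the miracle flatness argument of [GN, App. A].

**Proposition 4.3.** *Let $M\neq0$ be a finite free $\Lambda$-module. Let $\mathbb T$ be a complete Noetherian local $\mathcal O$-algebra with residue field $k$, acting faithfully and continuously on $M$ by $\Lambda$-linear maps. Assume*

$$\dim\mathbb T\leq\beta+1,\qquad\dim M/\mathfrak m_{\mathbb T}M\leq\nu.$$

*Let $\mathfrak q$ be a prime of $\mathbb T$ not containing $\varpi$. Then $M/\mathfrak qM$ has a $\varpi$-torsion free quotient $M'$ with $\dim M'=\nu+\dim\mathbb T/\mathfrak q$.*

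*Proof.* The ring $\mathbb T$ is finite over a subring $A_0\simeq\mathcal O[[y_1,\dots,y_d]]$ with $d\leq\beta$. Take any system of parameters of $A_0$. The quotient of $M$ by it has dimension at most $\nu$, while $\dim M=\nu+\beta+1$. By (4.1), $d=\beta$ and each successive parameter lowers the dimension by exactly one.

Suppose that $N$ is Cohen–Macaulay and $\dim N/fN<\dim N$. By additivity of multiplicities, $\ker f$ has smaller dimension than $N$, so it is zero. The long exact sequence of Ext groups then shows that $N/fN$ is Cohen–Macaulay. By induction, every system of parameters of $A_0$ is $M$-regular, with Cohen–Macaulay successive quotients. In particular $\operatorname{Tor}_1^{A_0}(k,M)=0$. By the topological Nakayama lemma, $M$ is a product of copies of $A_0$.

Next we show that $M$ has a faithful finitely generated $\mathbb T$-module quotient $Y$. Each coordinate $M\to A_0$ induces a $\mathbb T$-linear map $M\to\operatorname{Hom}_{A_0}(\mathbb T,A_0)$, and these maps are jointly injective. Consider the images of $M$ under finite sets of these maps. Their annihilators form a filtered family of $A_0$-saturated ideals of $\mathbb T$ with zero intersection. A member of minimal $A_0$-rank is zero, and this gives $Y$.

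Put $a=\beta+1-\dim\mathbb T/\mathfrak q$. Choose $f_1,\dots,f_a\in\mathfrak q\cap A_0$ such that $f_1,\dots,f_a,\varpi$ is part of a system of parameters. Then $N=M/(f_1,\dots,f_a)M$ is $\varpi$-torsion free and Cohen–Macaulay, of dimension $\nu+\dim\mathbb T/\mathfrak q$.

The module $N$ surjects onto $Y/(f_1,\dots,f_a)Y$, whose support contains $\mathfrak q$. Thus
$$(f_1,\dots,f_a)\subset\operatorname{Ann}_{\mathbb T}N\subset\mathfrak q.$$
By comparing dimensions, $\mathfrak q$ is minimal over $\operatorname{Ann}_{\mathbb T}N$, hence associated to it. So there is $g\in\mathbb T$ with $gN\neq0$ and $\mathfrak qgN=0$. The module $M'=gN$ is a quotient of $M/\mathfrak qM$ and a nonzero submodule of $N$. It therefore has the required properties. ∎

## 5 Global theory: dimension of automorphic families

### 5.1 Classical theory: unitary groups

Let $F$ be totally real or CM, with $p$ unramified in $F$. Enlarge $S$ so that it contains the primes ramified in $F$. Choose distinct primes $\ell_1,\ell_2,\ell_3\notin S$ with

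$$\ell_1\equiv-1\bmod 8\prod_{\ell\in S}\ell,\qquad\ell_2\equiv-1\bmod4\ell_1,\qquad\ell_3\equiv-1\bmod4\ell_2,\qquad\ell_3\equiv1\bmod\ell_1 .$$

Put $F'=F(\sqrt{-\ell_1},\sqrt{-\ell_2},\sqrt{-\ell_3})$ and $S'=S\cup\{\ell_1,\ell_2,\ell_3\}$. The field $F'$ is CM, $p$ is unramified in it, and $4\mid[F'^+:\mathbb Q]$. Every prime of $S'$ splits in one of the fields $\mathbb Q(\sqrt{-\ell_i})$. So $F'/F'^+$ is split above $S'$ and unramified at all finite places.

A cuspidal representation of $\mathrm{GL}_n(\mathbb A_F)$ unramified outside $S$ has cuspidal base change to $F'$. Indeed, each of the three quadratic steps is ramified at a place where the representation is unramified [AC].

Fix an embedding $\mathbb Q(\sqrt{-\ell_1})\to\mathbb Q_p$, inducing a prime $\mathfrak p$. Let $\Sigma$ be the set of embeddings $F'\to E$ extending it. The restriction $\Sigma\to\operatorname{Hom}(F,E)$ is surjective and commutes with Frobenius.

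For each $N$, let $U_N$ be the unitary group in $N$ variables for $F'/F'^+$ which is compact at infinity and quasi-split at all finite places. We identify $U_N(F'^+\otimes\mathbb Q_p)$ with $\prod_{v\mid\mathfrak p}\mathrm{GL}_N(F'_v)$. We abbreviate "regular algebraic, conjugate self-dual, cuspidal" to RACSDC. We use the following facts ([La, §5], [EGH, Thm. 7.2.1], [Ca1], [Ca2]).

**(U1)** A RACSDC representation of $\mathrm{GL}_N(\mathbb A_{F'})$ unramified outside $S'$ descends to an automorphic representation of $U_N$ unramified outside $S'$, with the same components at the split places.

**(U2)** An automorphic representation of $U_N$ of weight $\lambda$ has a semisimple Galois representation $r$ with $r^c\simeq r^\vee\varepsilon^{1-N}$. It is de Rham with Hodge–Tate weights $\lambda_{\tau,j}+N-j$, and crystalline if the automorphic representation is unramified above $p$.

**(U3)** If the automorphic representation in (U2) is supercuspidal at a split place, its base change is RACSDC. The Galois representation of a RACSDC representation satisfies local-global compatibility at all finite places.

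We also use a theorem of Thorne [Th, Thm. A].

**(U4)** If $\Pi$ is RACSDC and $r_\Pi|_{G_{F'(\mu_{p^\infty})}}$ is irreducible, then $H^1_f(F'^+,\operatorname{ad}r_\Pi)=0$.

For an $n$-dimensional representation or determinant $r$ of $G_{F',S'}$, put

$$\tilde r=r\oplus r^{c,\vee}\varepsilon^{1-2n}.$$

**Proposition 5.1.** *There is a finite set $\mathcal X$ of Hodge–Tate characters of $G_{F',S'}$ with the following property. Let $\pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_n(\mathbb A_{F'})$ unramified outside $S'$, and let $R$ be the deformation ring of the reduction of $\tilde r_\pi$. Then $\tilde r_\pi$ lies in the closure in $\operatorname{Spec}R$ of the points of the form*

$$\bigoplus_ir_{\Pi_i}\otimes\chi_i,\qquad\Pi_i\text{ RACSDC and unramified outside }S',\quad\chi_i\in\mathcal X.\tag{5.1}$$

*Proof.* This is a reformulation of the main step in the construction of $r_\pi$ ([HLTT, §6]; see also [Sch, Thm. 4.3.1 and §5.2]). Put $\pi_a=\pi\otimes|\det|^a$. That step gives the following, for every large $a$ and every $m$. The system of unramified Hecke eigenvalues corresponding to $\tilde r_{\pi_a}$, taken modulo $p^m$, factors through the Hecke algebra of finitely many cuspidal representations of the quasi-split unitary similitude group in $2n$ variables. These are cohomological and unramified outside $S'$.

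By base change and the description of the discrete spectrum of general linear groups [HLTT, Thm. 1.2, Cor. 1.3], the Galois representations of these cuspidal representations have the form (5.1). Each $\chi_i$ is a power of $\varepsilon$ with exponent bounded in terms of $n$, possibly multiplied by the character attached to $\mu|\cdot|^{1/2}$. Here $\mu$ is a fixed conjugate self-dual Hecke character of half-integral infinity type. We may take $\mu$ to be the base change of a unitarized canonical character of $\mathbb Q(\sqrt{-\ell_1})$, so it is unramified outside $S'$. This defines $\mathcal X$.

Localize the finite Hecke algebra above at the residual eigensystem. It becomes a quotient of $R$ on which every element vanishing at all the points (5.1) is zero. Take $a$ divisible by $(p-1)p^m$, so that $\tilde r_{\pi_a}\equiv\tilde r_\pi\bmod p^m$. Then such an element vanishes modulo $p^m$ at $\tilde r_\pi$. This holds for every $m$. ∎

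### 5.2 $p$-adic theory: completed homology and Hecke algebras

Let $\bar r_1,\dots,\bar r_m$ be reductions of Galois representations of RACSDC representations unramified outside $S'$, of dimensions $N_1,\dots,N_m$.

At a place $v\nmid p$, the conductor exponent of a lift of $\bar r_i$ is at most $N_i$ plus the Swan conductor of $\bar r_i$. So by (U1) and (U3) we can fix a sufficiently small tame level for $U_{N_i}$, hyperspecial outside $S'$, at which all the RACSDC lifts of $\bar r_i$ unramified outside $S'$ occur.

Let $M_i$ be the completed homology of this tame level, localized at $\bar r_i$. It is the $\mathcal O$-dual of the corresponding space of $p$-adic automorphic forms. It is finite projective over $\mathcal O[[K_{i,0}]]$, where $K_{i,0}=\prod_{v\mid\mathfrak p}\mathrm{GL}_{N_i}(\mathcal O_{F'_v})$. The big Hecke algebra $\mathbb T_i$ acting on it is a quotient of $R_{\bar r_i}$.

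We apply §4 with

$$\mathfrak L=\prod_i\prod_{v\mid\mathfrak p}\mathrm M_{N_i}(\mathcal O_{F'_v}),\qquad I=\{1,\dots,m\}\times\Sigma,\qquad M=\widehat{\bigotimes}_iM_i .$$

The module $M$ is finite free over $\Lambda$. Let $\mathbb T$ be the image of $\widehat\bigotimes_i\mathbb T_i$ in $\operatorname{End}_\Lambda(M)$. Every tuple $(r_{\Pi_i})$ of lifts as above is a point of $\mathbb T$.

Let $W_\lambda$ be the algebraic representation of highest weight $\lambda$. Then $\operatorname{Hom}_K(M,W_\lambda)$ is a space of classical automorphic forms of weight $\lambda$, on which $\mathbb T$ acts semisimply.

**Lemma 5.2.** *Each of the following sets is dense in $\operatorname{Spec}\mathbb T_i$:*

*(i) the classical points unramified above $p$;*

*(ii) the classical points supercuspidal at every $v\mid\mathfrak p$.*

*Proof.* (i) Polynomial functions are dense in the continuous functions on $K_{i,0}$, and $M_i$ is projective. So $\mathbb T_i$ acts faithfully on $\bigoplus_\lambda\operatorname{Hom}_{K_{i,0}}(M_i,W_\lambda)$.

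(ii) We follow [EP]. For $a\geq1$, let $K_{i,a}$ be the principal congruence subgroup of level $p^a$. Let $\psi_a$ be a character of $K_{i,a}$ given at each $v$ by $1+p^ax\mapsto\psi(\operatorname{tr}\gamma\bar x)$. Here $\psi$ is a nontrivial additive character of the residue field, and $\gamma$ is a matrix over that field with irreducible characteristic polynomial. An irreducible smooth representation containing $\psi_a$ is supercuspidal [Cy].

The $\psi_a$-coinvariants of $M_i$ are free over $\mathcal O$, with reduction $(M_i/\varpi)_{K_{i,a}}$. An equivariant endomorphism of $M_i$ which kills them for all $a$ is therefore divisible by $\varpi$. Its quotient by $\varpi$ has the same property. So it is zero. ∎

**Lemma 5.3.** $\dim\mathbb T\leq\beta+1$.

*Proof.* Put $N=N_i$. Since $\mathbb T_i$ is $\varpi$-torsion free, it suffices to show that each component of $\operatorname{Spec}\mathbb T_i[1/p]$ has dimension at most $[F'^+:\mathbb Q]N(N+1)/2$.

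Consider the finitely many characters $\chi\neq1$ of $\operatorname{Gal}(F'(\mu_{p^\infty})/F')$ with $\chi^N=1$. They are ramified above $p$, because $p$ is unramified in $F'$. So the closed locus where $r_x\simeq r_x\otimes\chi$ contains no crystalline point. By Lem. 5.2(i) it is nowhere dense. By Lem. 5.2(ii), each component contains a supercuspidal classical point $x$ outside all these loci.

Put $r=r_x$. By (U3), $r$ comes from a RACSDC representation and is irreducible. The $G_{F'(\mu_{p^\infty})}$-invariants of $\operatorname{End}(r)$ are a sum of characters $\chi$ with $r\simeq r\otimes\chi$, and these satisfy $\chi^N=1$. So the invariants are the scalars, and (U4) applies.

The tangent space of $\mathbb T_i[1/p]$ at $x$ embeds in $H^1(G_{F'^+,S'},\operatorname{ad}r)$. By (U4), this embeds in the sum of the local groups $H^1/H^1_f$ at the places above $S'$, all of which are split in $F'$. Genericity and local-global compatibility give $H^0(F'_v,\operatorname{ad}r(1))=0$ [All, §1.3]. By local duality and the Euler characteristic formula, $H^1/H^1_f$ is zero for $v\nmid p$, and has dimension $[F'_v:\mathbb Q_p]N(N+1)/2$ for $v\mid\mathfrak p$. Summing gives the bound. ∎

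Let $P_{i,\tau}$, for $(i,\tau)\in I$, be the Sen polynomials on $\mathbb T^{\mathrm{rig}}$. By the Harish-Chandra isomorphism there is a monic polynomial $\mathsf P_{i,\tau}\in Z(\mathfrak g)[T]$ acting on each $W_\lambda$ by
$$\prod_j(T-\lambda_{i,\tau,j}-N_i+j).$$
The coefficient $\mathsf P_{i,\tau}^{[j]}$ has degree $j$, and its image in $\operatorname{Sym}^j\mathfrak g$ is $\det(T-\mathsf E_{i,\tau})^{[j]}$.

Let $\mathcal P$ be the weighted polynomial ring over $E$ in the coefficients of a generic tuple $(Q_{i,\tau})$ of monic polynomials of degrees $N_i$. An element $f\in\mathcal P$ gives a function $f(P)$ on $\mathbb T^{\mathrm{rig}}$ and an element $f(\mathsf P)\in Z(\mathfrak g)$.

Choose a surjection $\mathcal O[[t_1,\dots,t_\delta]]\to\mathbb T$. The open polydisc is a Stein space, so every function on $\mathbb T^{\mathrm{rig}}$ lifts to $\mathcal H$. A power of each $t_j$ maps $M$ into $\mathfrak m_\Lambda M$. So $t_j$ has spectral radius less than $1$ on each $\mathcal D_\rho\otimes_\Lambda M$, and $\mathcal H$ acts on $D(K,E)\otimes_\Lambda M$. The next lemma is a case of the results of [DPS]; we recall the argument.

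**Lemma 5.4.** *If $\zeta\in\mathcal H$ lifts $f(P)$, then $\zeta$ and $f(\mathsf P)$ agree on $D(K,E)\otimes_\Lambda M$.*

*Proof.* Polynomial functions are dense in the locally analytic functions on $K$, and $M$ is free. So an element of $D(K,E)\otimes_\Lambda M$ is zero as soon as it is killed by all Hecke eigenvectors in $\operatorname{Hom}_K(M,W_\lambda)\otimes\overline{\mathbb Q}_p$, for all $\lambda$. Each of these kills the image of $\zeta-f(\mathsf P)$, by (U2). ∎

Let $\mathfrak q$ be a prime of $\mathbb T$ not containing $\varpi$. Let $q\in\mathcal P$ be homogeneous of weight $e\geq1$, with coefficients in $\mathcal O$. We call $q$ a *leading relation* of $\mathfrak q$ if there is $q'\in\mathcal P$, all of whose terms have weight less than $e$, such that $(q+q')(P)$ vanishes at every point of $\mathbb T/\mathfrak q$.

Let $\mathcal B_{\mathfrak q}\subset\mathcal B$ be the closed subset of those $Q$ such that $\bar q(Q)=0$ in $\kappa[s]$ for all leading relations $q$.

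**Theorem 5.5.** $\dim\mathbb T/\mathfrak q\leq1+\dim\mathcal B_{\mathfrak q}$.

*Proof.* Let $\mathbf e_1,\dots,\mathbf e_u$ be a $\Lambda$-basis of $M$, and write $M=(\Lambda')^u/J$. Let $f$ be one of the variables $Q_{i,\tau}^{[j]}$, and let $\zeta\in\mathcal H$ lift $f(P)$.

For a partial sum $\zeta_a$ of $\zeta$, the element $\zeta_a\mathbf e_l\in\Lambda'[1/p]^u$ is congruent modulo $J[1/p]$ to its image in $M[1/p]=\Lambda[1/p]^u$. Passing to the limit and using Lem. 5.4 gives $(f(\mathsf P)-\zeta)\mathbf e_l\in\bar J_{\rho,\eta}$. By Prop. 4.2,

$$\operatorname{Ch}(M/\mathfrak m_{\mathbb T}M)\subset h^{-1}(0).$$

So $\dim M/\mathfrak m_{\mathbb T}M\leq\nu$ by Prop. 3.4. Together with Lem. 5.3, this allows us to apply Prop. 4.3. We obtain a $\varpi$-torsion free quotient $M'=\Lambda^u/J'$ with $J'\supset\mathfrak qM$. By (4.1),

$$\dim\operatorname{Ch}(M')\geq\nu+\dim\mathbb T/\mathfrak q-1.$$

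Now let $q$ be a leading relation, put $f=q+q'$, and let $\zeta$ lift $f(P)$. The function $\zeta$ vanishes on the reduced closed subspace $(\mathbb T/\mathfrak q)^{\mathrm{rig}}$ of the polydisc. So $\zeta=\sum_ja_j\zeta_j$, where $\zeta_j\in\mathcal H$ and the $a_j$ generate the preimage of $\mathfrak q$ in $\mathcal O[[t]]$. By Lem. 5.4, $f(\mathsf P)\mathbf e_l$ lies in the closure of $\mathfrak qM[1/p]$ in $\mathcal D_\rho^u$.

Apply Prop. 4.2 to $M'$, with no variables $t$, with $z=f(\mathsf P)$ and with the zero function in place of $\zeta$. This gives $\operatorname{Ch}(M')\subset h^{-1}(\mathcal B_{\mathfrak q})$. By Prop. 3.4,

$$\dim\operatorname{Ch}(M')\leq\nu+\dim\mathcal B_{\mathfrak q}.$$

The theorem follows from the two inequalities. ∎

### 5.3 Families with dense automorphic points

Let $F_0$ be a subfield of $F$; it is totally real or CM. We say that a weight $\lambda$ *comes from $F_0$* if $\lambda_\sigma$ depends only on $\sigma|_{F_0}$. For $F_0=F$ this is no condition.

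**Theorem 5.6.** *Let $F$ be totally real or CM, let $p$ be odd and unramified in $F$, and let $\bar r:G_{F,S}\to\mathrm{GL}_n(k)$ be continuous and semisimple. Let $A$ be a family. Assume that the automorphic points whose weight comes from $F_0$ are Zariski dense in $A^{\mathrm{rig}}$. Then*

$$\dim A^{\mathrm{rig}}\leq b(F_0,n).$$

*Proof.* *Step 1: fixing the purity weight.* Choose an embedding $\sigma_0$ and define the analytic function
$$w=-\tfrac1n\big(P_{\sigma_0}^{[1]}+P_{\sigma_0c}^{[1]}\big).$$
By density, (2.2) holds on all of $A^{\mathrm{rig}}$, and $P_\sigma$ depends only on $\sigma|_{F_0}$.

Let $\Delta\in A^\times$ be the value of the determinant character on the image of $1+p\in\prod_{v\mid p}\mathcal O_{F_v}^\times$ under the Artin map. Up to sign, $\log\Delta/\log(1+p)$ is the sum of all the Sen weights, which is $n[F:\mathbb Q]w/2$.

Enlarging $E$, choose an $E$-point $x_0$ of $A$. Let $A_1$ be the quotient of $A$ by a minimal prime over $(\Delta-\Delta(x_0))$ contained in $\ker x_0$. Then $A_1$ is a family, $w$ is constant on $A_1^{\mathrm{rig}}$, and

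$$\dim A_1\geq\dim A-1=\dim A^{\mathrm{rig}}.$$

*Step 2: passing to unitary groups.* Let $R$ be the deformation ring of the $2n$-dimensional representation obtained from $\bar r|_{G_{F',S'}}$ by the operation $r\mapsto\tilde r$. The same operation gives a morphism $R\to A$. For $g\in G_F$ we have $g^2\in G_{F'}$, so the roots of the characteristic polynomial of $g$ over $A$ are integral over $R$. By Lem. 2.1, $R\to A$ is finite.

By density and Prop. 5.1, the image of $\operatorname{Spec}A$ lies in the closure of the points (5.1). Only finitely many tuples $(\bar r_{\Pi_i},\chi_i)_i$ occur among these points. Each tuple gives a Hecke algebra $\mathbb T$ as in §5.2, with a morphism $R\to\mathbb T$ defined by $(r_i)\mapsto\bigoplus r_i\otimes\chi_i$. This morphism is finite by Lem. 2.1, so it has closed image on spectra.

Hence $\ker(R\to A_1)$ is the contraction of a prime $\mathfrak q$ of one of these rings $\mathbb T$. We have $\varpi\notin\mathfrak q$ and $\dim\mathbb T/\mathfrak q=\dim A_1$. By Thm. 5.5, it remains to prove that

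$$\dim\mathcal B_{\mathfrak q}\leq b(F_0,n)-1.$$

*Step 3: the leading relations.* By finiteness, for every point $y$ of $\mathbb T/\mathfrak q$ there is a point $x$ of $A_1$ with the same image in $R^{\mathrm{rig}}$. Let $\tau\in\Sigma$ and $\sigma=\tau|_F$, and let $k_{i,\tau}$ be the $\tau$-weight of $\chi_i$. By (2.2), at every such pair $(x,y)$ we have

$$\prod_iP_{i,\tau}(T-k_{i,\tau})=P_\sigma(T)\,P_\sigma(T+w+1-2n).\tag{5.2}$$

For a monic polynomial $Q$ of degree $2n$, let $\operatorname{rt}(Q)$ be the unique monic polynomial of degree $n$ with $\deg(Q-\operatorname{rt}(Q)^2)<n$. The coefficient $\operatorname{rt}(Q)^{[j]}$ is a homogeneous polynomial of weight $j$ over $\mathbb Z[1/2]$ in the coefficients of $Q$. Put $Q_\tau=\prod_iQ_{i,\tau}\in\mathcal P[T]$.

Let $\mathcal F_j$ be the space of functions of $(x,y)$ of the form $f(P)(y)$, where all terms of $f\in\mathcal P$ have weight at most $j$. The shifts in (5.2) are constants, so they contribute only terms of lower weight. Compare the coefficients of $T^{2n-j}$ in (5.2). By induction on $j$ we get $P_\sigma^{[j]}\in\mathcal F_j$ for $j\leq n$, and, modulo $\mathcal F_{j-1}$,

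$$P_\sigma^{[j]}\equiv\operatorname{rt}(Q_\tau)^{[j]}\quad(j\leq n),\qquad(P_\sigma^2)^{[j]}\equiv Q_\tau^{[j]}\quad(j\leq2n).$$

Similarly, (2.2) gives $P_{\sigma c}^{[j]}\equiv(-1)^jP_\sigma^{[j]}$. Since $p$ is odd, the following polynomials have coefficients in $\mathcal O$, and are therefore leading relations of $\mathfrak q$:

- the coefficients of $Q_\tau-\operatorname{rt}(Q_\tau)^2$;
- $\operatorname{rt}(Q_{\tau'})^{[j]}-\operatorname{rt}(Q_\tau)^{[j]}$, if $\tau'|_{F_0}=\tau|_{F_0}$;
- $\operatorname{rt}(Q_{\tau'})^{[j]}-(-1)^j\operatorname{rt}(Q_\tau)^{[j]}$, if $\tau'|_{F_0}=\tau c|_{F_0}$.

*Step 4: counting.* Let $(Q_{i,\tau})$ be a $\kappa$-point of $\mathcal B_{\mathfrak q}$. By Step 3, there are monic polynomials $H_\sigma\in\kappa[s][T]$ of degree $n$, indexed by the embeddings $\sigma$ of $F_0$, such that

$$\prod_iQ_{i,\tau}=H_{\tau|F_0}^2,\qquad H_{\sigma c}^{[j]}=(-1)^jH_\sigma^{[j]}.$$

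The morphism $(Q_{i,\tau})\mapsto(H_\sigma)$ has finite fibres, by unique factorization in $\kappa[s,T]$.

The operation $\operatorname{rt}$ is homogeneous and defined over $\mathbb F_p$. So the $H_\sigma$ also satisfy (3.1). Hence $(H_\sigma)$ is determined by the coefficients of $1,s,\dots,s^{j-1}$ in the $H_\sigma^{[j]}$. This gives $j$ parameters for each pair $(\sigma,j)$.

If $F_0$ is totally real, then $H_\sigma^{[j]}=0$ for odd $j$. So

$$\dim\mathcal B_{\mathfrak q}\leq[F_0:\mathbb Q]\sum_{j\leq n,\ j\text{ even}}j=b(F_0,n)-1.$$

If $F_0$ is CM, then $H_\sigma$ determines $H_{\sigma c}$. So

$$\dim\mathcal B_{\mathfrak q}\leq[F_0^+:\mathbb Q]\sum_{j\leq n}j=b(F_0,n)-1.\qquad∎$$

**Corollary 5.7.** *Let $F$ be totally real or CM, and let $p$ be odd and unramified in $F$. Let $X$ be an irreducible component of $\mathfrak X(\bar r)$ containing a point $x$ with $r_x$ irreducible. (This is automatic if $\bar r$ is absolutely irreducible.)*

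*(i) If $n\geq3$, or if $n=2$ and $F$ is CM, then the automorphic points are not Zariski dense in $X$.*

*(ii) If $n=2$ and $F\neq\mathbb Q$ is totally real, then the automorphic points of parallel weight are not Zariski dense in $X$.*

*Proof.* Suppose that the points in question are dense. Then one of them, say $x$, has $r_x$ irreducible and lies on no other component. After enlarging $E$, the completed local ring of $\mathfrak X(\bar r)$ at $x$ is the deformation ring of $r_x$ [Ch2]. By obstruction theory and the global Euler characteristic formula,

$$\dim X\geq1+\sum_{v\mid\infty}\big([F_v:\mathbb R]\,n^2-\dim H^0(F_v,\operatorname{ad}r_x)\big).$$

A complex place contributes $n^2$, which exceeds $n(n+1)/2$ for $n\geq2$.

At a real place, complex conjugation has trace $0$ or $\pm1$ on $r_x$ [CL]. So the place contributes $\lfloor n^2/2\rfloor$, which exceeds $\lfloor n/2\rfloor(\lfloor n/2\rfloor+1)$ for $n\geq3$.

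In case (i) we get $\dim X>b(F,n)$. In case (ii) we get $\dim X\geq1+2[F:\mathbb Q]>3=b(\mathbb Q,2)$. Both contradict Thm. 5.6. ∎

**Remark 5.8.** The bound in Thm. 5.6 cannot be lowered in general. For $F=\mathbb Q$, it is attained for $n=2$ by the spaces of [GM], and for $n=3$ by their symmetric squares. For $F$ CM, [Ch1] and [HS] give conjugate self-dual components of dimension $[F^+:\mathbb Q]n(n+1)/2$ with dense automorphic points. Twisting them by the characters of the cyclotomic $\mathbb Z_p$-extension gives families of dimension $b(F,n)$.

## References

[A'C] L. A'Campo, *Rigidity of automorphic Galois representations over CM fields*, Int. Math. Res. Not. (2024).

[AC] J. Arthur, L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Stud. 120, 1989.

[All] P. Allen, *Deformations of polarized automorphic Galois representations and adjoint Selmer groups*, Duke Math. J. 165 (2016).

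[APS] A. Ash, D. Pollack, G. Stevens, *Rigidity of $p$-adic cohomology classes of congruence subgroups of $\mathrm{GL}(n,\mathbb Z)$*, Proc. London Math. Soc. 96 (2008).

[Bö] G. Böckle, *On the density of modular points in universal deformation spaces*, Amer. J. Math. 123 (2001).

[Ca1] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012).

[Ca2] A. Caraiani, *Monodromy and local-global compatibility for $l=p$*, Algebra Number Theory 8 (2014).

[Ch1] G. Chenevier, *On the infinite fern of Galois representations of unitary type*, Ann. Sci. Éc. Norm. Supér. 44 (2011).

[Ch2] G. Chenevier, *The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, in Automorphic forms and Galois representations I, 2014.

[Chi] K. Childers, *Galois deformation spaces with a sparsity of automorphic points*, arXiv:2001.04956.

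[Cl] L. Clozel, *Motifs et formes automorphes: applications du principe de fonctorialité*, in Automorphic forms, Shimura varieties, and $L$-functions I, 1990.

[CL] A. Caraiani, B. V. Le Hung, *On the image of complex conjugation in certain Galois representations*, Compos. Math. 152 (2016).

[CM] F. Calegari, B. Mazur, *Nearly ordinary Galois deformations over arbitrary number fields*, J. Inst. Math. Jussieu 8 (2009).

[Co] B. Conrad, *Irreducible components of rigid spaces*, Ann. Inst. Fourier 49 (1999).

[Cy] H. Carayol, *Représentations cuspidales du groupe linéaire*, Ann. Sci. Éc. Norm. Supér. 17 (1984).

[DPS] G. Dospinescu, V. Paškūnas, B. Schraen, *Infinitesimal characters in arithmetic families*, arXiv:2012.01041.

[EGH] M. Emerton, T. Gee, F. Herzig, *Weight cycling and Serre-type conjectures for unitary groups*, Duke Math. J. 162 (2013).

[EP] M. Emerton, V. Paškūnas, *On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras*, J. Éc. polytech. Math. 7 (2020).

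[Gi] V. Ginzburg, *The global nilpotent variety is Lagrangian*, Duke Math. J. 109 (2001).

[GM] F. Gouvêa, B. Mazur, *On the density of modular representations*, in Computational perspectives on number theory, 1998.

[GN] T. Gee, J. Newton, *Patching and the completed homology of locally symmetric spaces*, J. Inst. Math. Jussieu 21 (2022).

[He] B. Hevesi, *Ordinary parts and local-global compatibility at $\ell=p$*, arXiv:2311.13514.

[HLTT] M. Harris, K.-W. Lan, R. Taylor, J. Thorne, *On the rigid cohomology of certain Shimura varieties*, Res. Math. Sci. 3 (2016).

[HMS] E. Hellmann, C. Margerin, B. Schraen, *Density of automorphic points in deformation rings of polarized global Galois representations*, arXiv:1811.09116.

[HS] V. Hernandez, B. Schraen, *The infinite fern in higher dimensions*, arXiv:2210.10564.

[La] J.-P. Labesse, *Changement de base CM et séries discrètes*, in On the stabilization of the trace formula, 2011.

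[PQ] V. Paškūnas, J. Quast, *Infinitesimal characters and Lafforgue's pseudocharacters*, arXiv:2505.03544.

[Sch] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).

[So] R. Sorgdrager, *Gelfand-Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units*, arXiv:2602.08856.

[ST] P. Schneider, J. Teitelbaum, *Algebras of $p$-adic distributions and admissible representations*, Invent. Math. 153 (2003).

[Th] J. Thorne, *On the vanishing of adjoint Bloch–Kato Selmer groups of irreducible automorphic Galois representations*, arXiv:2207.04925.

[Ve] O. Venjakob, *On the structure theory of the Iwasawa algebra of a $p$-adic Lie group*, J. Eur. Math. Soc. 4 (2002).
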